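\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\bS{\mathbb{S}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cc{\mathbf{c}}
\def\LL{\mathsf{L}}
\def\fh{\mathfrak{h}}
\def\sh{\mathsf{h}}
\def\sn{\mathsf{n}}
\def\eps{\varepsilon}
\def\pd{\partial}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\parskip \medskipamount

\title{The determinant of the Liouville diffusion\\ and the central charge}
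\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polyakov defined Liouville quantum gravity with matter central charge $\cc$ as a uniform random surface weighted by $(\det\Delta)^{-\cc/2}$. The mathematical theory starts instead from the exponential of a Gaussian Free Field, and takes the relation $\cc=25-6(2/\gamma+\gamma/2)^2$ from the David--Distler--Kawai ansatz. We prove that the surfaces so constructed obey Polyakov's definition, in its differential form, where $\Delta$ is the generator of their own diffusion. On every closed Riemann surface and for every $\cc<1$, differentiating the law of the surface in $\cc$ has the same effect as inserting $-\frac12\log\det\Delta$, renormalised by a deterministic constant. We also show that the constant term of the expected heat trace is $\frac\chi6(1-\gamma^4/16)^{-1}$, which is twice the derivative in $\cc$ of the string susceptibility.

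The proof continues the spectral zeta function analytically under the expectation. It relies on the Brownian loop measure and on an exact identity for the quantum clock of a Brownian loop.
\end{abstract}

\section{Introduction}

Liouville quantum gravity has two definitions. In the original one, due to Polyakov \cite{Pol}, a surface is chosen ``uniformly at random'' and weighted by $(\det\Delta)^{-\cc/2}$, the partition function of $\cc$ free fields living on it. In the second, a Riemann surface is given the area measure $e^{\gamma X}$, where $X$ is a Gaussian Free Field and
\begin{equation}\label{ddk}
\cc=25-6Q^2,\qquad Q=\frac2\gamma+\frac\gamma2 .
\end{equation}
The passage from the first definition to the second is the ansatz of David \cite{Dav} and Distler and Kawai \cite{DK}. The rigorous theory \cite{DS,DKRV,DRV,GuRV} begins after this step.

Since the construction of the Liouville diffusion by Berestycki \cite{Ber} and by Garban, Rhodes and Vargas \cite{GRV}, the surfaces of the second definition have had a Laplacian of their own. Its spectrum is discrete \cite{AK,MRVZ} and obeys a Weyl law \cite{BW}. It therefore makes sense to ask whether the first definition is \emph{true}: does weighting by the determinant of this operator change $\gamma$ according to \eqref{ddk}? Berestycki and Klein \cite{BK} state this prediction, with the proviso that the determinant has yet to be defined. See also the survey \cite{BerS}.

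We prove here that the prediction holds in differential form, for all $\gamma\in(0,2)$, in every genus, and including the dependence on the conformal structure. The proof computes $d\cc/d\gamma$ from the diffusion, so it derives \eqref{ddk} up to the additive constant.

\noindent\textbf{Earlier work.} The closest result is due to Ang, Park, Pfeffer and Sheffield \cite{APPS}. They project the field onto a finite-dimensional space attached to a random square subdivision, form the metric $e^{2X/Q}|dz|^2$ from the projection, and show that weighting by its determinant shifts $\cc$ by any prescribed amount. The determinant there is that of an approximating surface, and the exponent $2/Q$ is part of the definition. We use the spectrum of the random surface itself, and the exponent $2/Q$ comes out of the proof (Lemma \ref{L:q}). As in \cite{APPS}, determinants are handled through the loop measure of \cite{LW,LJ}. The leading term of the heat trace was found in \cite{BW}, and the exponent of its boundary correction in \cite{BK}. Mellin transforms of the Liouville heat kernel were used in \cite{DB,BGRV} to study the KPZ relation.

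\subsection{Looking for the right statement}

This subsection is informal. A family of measures has the form $\LL_\cc=e^{\cc V}\LL_0$ exactly when
\begin{equation}\label{expfam}
\pd_\cc\LL_\cc[F]=\LL_\cc[FV]\qquad\text{for all $\cc$ and all test functions $F$.}
\end{equation}
In our case the first form cannot be literally true. The area measure has dimension $2-\gamma^2/2$, so the laws for different $\cc$ are mutually singular. Equation \eqref{expfam} can survive, provided $V=-\frac12\log\det\Delta$ is a generalised random variable, defined through its integrals against smooth $F$. This is what we prove.

It is not clear in advance that the constants should agree. For a smooth metric $e^{2\varphi}g$, the Polyakov formula expresses $-\log\det\Delta$ through $\frac1{12\pi}\int|\nabla\varphi|^2$. Substituting $\varphi=\gamma X/2$ gives the wrong answer. We will find that the determinant has two parts. Points typical for Lebesgue measure contribute the Polyakov formula with $\varphi=X/Q$. The $\gamma$-thick points, where the diffusion spends its time, contribute a second term, which has no smooth analogue. Each part acts on $F$ as a multiple of $\pd_\gamma$, and the multiples add up to
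\[
\frac{\gamma}{6Q^2}+\frac{\gamma^2}{6Q^2(Q-\gamma)}=\frac{\gamma}{6Q(Q-\gamma)}=2\,\frac{d\gamma}{d\cc}.
\]

\subsection{Statements}

Let $\Sigma$ be a closed connected Riemann surface with Euler characteristic $\chi$. Give it a conformal metric $g$ of area one and constant curvature $K=2\pi\chi$. We write $v$, $d$ and $\Delta_g$ for its area measure, distance and Laplacian, and $\det'\Delta_g$ for the usual zeta-regularised determinant. Let $X$ be the Gaussian Free Field with zero average on $\Sigma$. Its covariance satisfies $-\Delta_gG(x,\cdot)=2\pi(\delta_x-1)$. For $\gamma\in(0,2)$, that is for $\cc<1$, let
\[
M=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma X_r}\,v,\qquad \mu=M/|M|,
\]
where $X_r$ is the circle average and $|M|$ is the total mass. Liouville quantum gravity of unit area on $\Sigma$ is the measure
\begin{equation}\label{defL}
\LL_\cc[F]=({\det}'\Delta_g)^{-\cc/2}\;\E\big[F(\mu)\,|M|^{\kappa}\big],\qquad \kappa=\frac{Q\chi}{\gamma}.
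\end{equation}
This is the definition of \cite{DKRV,DRV,GuRV} at fixed area. We have dropped factors which do not depend on $\cc$, and factors which depend only on $\gamma$ and $\chi$. In genus at least one, $\LL_\cc$ is finite. On the sphere it is infinite, because it is M\"obius invariant.

\begin{defn}
An observable is a function $F(\mu)=\phi(\int f_1d\mu,\dots,\int f_nd\mu)$, with $\phi$ and the $f_i$ smooth. On the sphere we also require that $F$ vanish in a weak neighbourhood of the set of Dirac masses.
\end{defn}

The observables determine $\LL_\cc$. The Liouville diffusion is Brownian motion time-changed by the additive functional with Revuz measure $\mu$. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of minus its generator, that is, of the form $\frac12\int|\nabla u|^2dv$ on $L^2(\mu)$. The heat trace, the zeta function and the cut-off determinant are
\[
\Theta(t)=\sum_{n\ge0}e^{-\lambda_nt},\qquad \zeta(s)=\sum_{n\ge1}\lambda_n^{-s},\qquad
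\log{\det}_\eps=-\int_\eps^\infty(\Theta(t)-1)\frac{dt}t .
\]
Put
\[
a=\frac1{\pi(2-\gamma^2/2)},\qquad b=\frac{\chi}{6\,(1-\gamma^4/16)} .
\]

\begin{theorem}\label{T:main}
Let $\gamma\in(0,2)$. There are constants $\delta_0(\gamma)>0$ and $\mathsf k(\gamma,\chi)$ such that, with $C_\eps=a/\eps+(b-1)\log(1/\eps)+\mathsf k$, for every $\Sigma$ and every observable $F$,
\begin{equation}\label{main}
\pd_\cc\LL_\cc[F]=-\tfrac12\,\LL_\cc\big[F\cdot(\log{\det}_\eps+C_\eps)\big]+O(\eps^{\delta_0})\qquad\text{as }\eps\to0 .
\end{equation}
Zeta regularisation gives the same result. The function $s\mapsto\LL_\cc[F\zeta(s)]$ continues from $1<\re s<1+\delta_0$ to $-\delta_0<\re s<1+\delta_0$, with no pole except at $1$. Its derivative at $0$ is $2\pd_\cc\LL_\cc[F]+\mathsf k'\LL_\cc[F]$, where $\mathsf k'$ depends only on $\gamma$ and $\chi$.
\end{theorem}

Thus \eqref{expfam} holds on the whole range $\cc<1$. The counterterm is deterministic, and does not depend on the conformal structure. We do not prove the stronger statement that $\LL_\cc$ weighted by $\det_\eps^{-\cc'/2}$ converges, after normalisation, to $\LL_{\cc+\cc'}$ for a fixed $\cc'\ne0$. Theorem \ref{T:main} is that statement with the derivative in $\cc'$ taken before the limit in $\eps$.

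\begin{cor}\label{C:cov}
In genus at least one, let $\mathbf E_\cc$ be $\LL_\cc$ normalised to be a probability. Then
\[
\pd_\cc\mathbf E_\cc[F]=-\tfrac12\lim_{\eps\to0}\cov_\cc(F,\log{\det}_\eps).
\]
On a torus, moreover, $\mathbf E_\cc[\log\det_\eps]+C_\eps\to\log\det'\Delta_g$.
\end{cor}

The same proof gives the analogue of the term $\chi/6$ in the classical heat trace.

\begin{theorem}\label{T:heat}
For every observable, $\LL_\cc[F\,\Theta(t)]=(a/t+b)\LL_\cc[F]+O(t^{\delta_0})$ as $t\to0$. Under $\mathbf E_\cc$ in genus at least one, and for the unit area quantum sphere,
\[
\mathbf E[\Theta(t)]=\frac{1}{\pi(2-\gamma^2/2)\,t}+\frac{\chi}{6(1-\gamma^4/16)}+O(t^{\delta_0}).
\]
\end{theorem}

The constant $a$ is that of \cite{BW}. The string susceptibility of \cite{KPZ,Dav,DK} is $\gamma_{\rm str}=2-\kappa$, and $b=2\,d\gamma_{\rm str}/d\cc$. For the Brownian sphere ($\gamma^2=8/3$) the constant term is $3/5$, against $1/3$ for a smooth sphere.

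\section{Proof of Theorem \ref{T:main}: Localisation}

Let
\[
\psi(s)=\gamma Qs-\gamma^2s^2/2 .
\]
Then $\psi(1)=2$, $\psi'(1)=\gamma(Q-\gamma)=2-\gamma^2/2$, and $\psi>2$ on $(1,4/\gamma^2)$. Fix $\theta>0$ with $1+4\theta<\min(2,4/\gamma^2)$ and put $p=1+\theta$. Fix $\nu\in(0,1)$ with $(1-\nu)\psi(p)>2$. Finally, $\delta>0$ will be small in terms of $\gamma,\theta,\nu$.

We write $\sigma=\re s$ and $\bS=\{-\delta\le\sigma\le1+\delta\}$. The notation $x\lesssim y$ means $x\le C(1+|s|)^Cy$ for $s\in\bS$ at distance at least $\delta/4$ from $0$ and $1$. Constants may depend on $\gamma,\delta,\Sigma,F$, but not on $s$, the point $z$ or the scales $j,k$ below. We write $L^{1+}$ for $L^r$ with some $r>1$.

\subsection{Loops and moments}

Let $p_\tau$ be the heat kernel of $\frac12\Delta_g$ and $P^\tau_{x,y}$ the law of the Brownian bridge. The loop measure is
\[
\Lambda=\int_\Sigma\Lambda_z\,v(dz),\qquad \Lambda_z=\int_0^\infty\frac{d\tau}\tau\,p_\tau(z,z)P^\tau_{z,z}.
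\]
The quantum clock of a loop $\omega$ of duration $\tau$ is $\ell=\lim_{r\to0}\int_0^\tau r^{\gamma^2/2}e^{\gamma X_r(\omega_t)}dt$, and we put $\bar\ell=\ell/|M|$.

We use the following standard facts. For a nonempty open set $U$, $M(U)$ has moments of every order $t<4/\gamma^2$, negative orders included. For $0\le t<4/\gamma^2$ we have $\E[M(B(x,r))^t]\le Cr^{\psi(t)}$ \cite{RV}. The clock of a Brownian motion also has moments of every order $t<4/\gamma^2$ \cite{Ber,GRV}. Each half of a bridge has bounded density with respect to Brownian motion, so scaling and convexity give, under $P^\tau_{z,z}$,
\begin{equation}\label{clock}
\E[\ell^t]\le C(\tau+1/\tau)^C\quad(t<4/\gamma^2),\qquad \E[\ell^{-1}]\le C/\tau\quad(\tau\ge1).
\end{equation}
A union bound gives $\E[\sup_xM(B(x,r))^p]\le Cr^{\psi(p)-2}$. Since $\mu\le1$, every moment of $\sup_x\mu(B(x,r))$ then decays like a power of $r$. Hence for each $n$,
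\[
\cU_n:=\sup_x\int(1+|G(x,y)|)^n\mu(dy)\quad\text{has all moments.}
\]

\begin{lemma}\label{L:trace}
Almost surely, the image of $\Lambda$ under $\bar\ell$ is $\Theta(t)\,dt/t$.
\end{lemma}

\begin{proof}
This is the invariance of loop measures under time change. The resolvent of the diffusion has density $u_\lambda(x,y)=\int_0^\infty p_\tau(x,y)E^\tau_{x,y}[e^{-\lambda\bar\ell}]d\tau$ with respect to $\mu$. Cutting a loop at two marked times, as in \cite{LJ}, gives
\[
\int\bar\ell^{\,2}e^{-\lambda\bar\ell}d\Lambda=\iint u_\lambda(x,y)^2\mu(dx)\mu(dy)=\sum_{n\ge0}(\lambda+\lambda_n)^{-2}=\int_0^\infty t^2e^{-\lambda t}\Theta(t)\frac{dt}t .
\]
We conclude by uniqueness of Laplace transforms.
\end{proof}

\subsection{The field near a point}

Around $z\in\Sigma$ take the coordinate $w$ in which $g=e^{2\varphi}|dw|^2$, with $\varphi=-\log(1+K|w|^2/4)$. Let $\rho_k=2^{-k}$ and $B_k=\{|w|<\rho_k\}$. Fix $k_0$ so large that $\overline{B_{k_0}}$ is embedded for every $z$ and $|K|\rho_{k_0}^2\le1$, and let $k_1=k_0+1$. In this coordinate $M$ and $\ell$ are the Euclidean area measure and clock of the field $h=X+Q\varphi$.

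Let $\cF_k$ be generated by the field outside $B_k$, and let $\fh_k$ be the harmonic extension of $h$ into $B_k$. Put
\[
S_k=\gamma\fh_k(0)+\gamma Q\log\rho_k,\qquad \hat h_k=h(\rho_k\,\cdot)-\fh_k(0),\qquad \hat\fh_k=\fh_k(\rho_k\,\cdot)-\fh_k(0).
\]
The last two are defined on the unit disc $\D$. For a function $f$ on $\D$ we write $\|f\|=\sup_{|u|\le1/2}|f(u)|$. Let $M_k$ be the restriction of $M$ to $\Sigma\setminus B_k$, and let $A=|M_{k_0}|$. All these objects depend on $z$. The variable $\underline A=\inf_zA$ has all negative moments.

The field $X$ is not quite Markov, but homogeneity repairs this. Let $\xi$ be the average of $X$ on $\pd B_{k_0}$, and define a finite measure on fields by
\[
\E_z[Y(X)]=\E\big[e^{Q\chi\xi}\,Y(X-\xi)\big].
\]
Say that $Y$ has degree $\kappa$ if $Y(X+t)=e^{\gamma\kappa t}Y(X)$ for constants $t$. Since $\gamma\kappa=Q\chi$, we have $\E_z[Y]=\E[Y]$ for such $Y$. This applies to all the quantities we have to estimate, and we pass between $\E$ and $\E_z$ without comment.

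Under $\E_z$, the field $h$ in $B_{k_0}$ is $\fh_{k_0}$ plus a Dirichlet free field independent of $\cF_{k_0}$. Indeed $X-\xi$ has this Markov property under $\E$. By Girsanov's theorem the weight adds a bounded function whose Laplacian in $B_{k_0}$ is $2\pi Q\chi=QK$, and this cancels $\Delta_g(Q\varphi)=-QK$. Conditional expectations will always refer to $\E_z$. By H\"older's inequality the moment bounds for $M$ remain valid under $\E_z$, uniformly in $z$.

\subsection{Bounds on the observable}

For a finite measure $m\neq0$ let
\[
\Phi_s(m)=|m|^{\kappa-s}F(m/|m|),\qquad\Phi=\Phi_0 .
\]
Thus $\Phi(M)\bar\ell^{\,s}=\Phi_s(M)\ell^s$. We abbreviate $\E[\Phi(M)]$ to $\E\Phi$. Let $\Phi_s'(m;x)$ and $\Phi_s''(m;x,y)$ be the derivatives in the directions $\delta_x$ and $\delta_y$. They are smooth in $x,y$, and $\|\Phi_s^{(i)}(m)\|$ denotes their $C^1$ norm.

\begin{lemma}\label{L:env}
Let $k_0$ be large enough. There are $\cN\in L^{1+}$ and a function $\mathsf w\ge0$ such that, for all $z$, all $m$ with $M_{k_0}\le m\le M$, all $i\le2$ and all $t\in[0,4]$,
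\[
\|\Phi^{(i)}_s(m)\|\le C(1+|s|)^2\frac{\mathsf w(m)}{|m|^{\sigma+i}},\qquad
\frac{\mathsf w(m)}{|m|^{t}}\le CA^{\kappa-t},\qquad \mathsf w(m)\frac{|M|}{|m|}\le\cN .
\]
Moreover $A^{\kappa-t}$ is bounded in $L^{1+}$, uniformly in $z$ and in $t\in[1+\delta/2,4]$.
\end{lemma}

\begin{proof}
If $\chi\le0$ then $\kappa\le0$, and we take $\mathsf w(m)=|m|^\kappa$ and $\cN=\underline A^{\kappa-1}|M|$.

On the sphere $\kappa=1+4/\gamma^2$, which gives the last assertion. There is a small $r>0$ such that $\Phi_s$ and its derivatives vanish at $m$ unless every ball of radius $r$ has $m$-mass at most $(1-r)|m|$. Let $\mathsf w(m)$ be $|m|^\kappa$ times the indicator of this condition. If $\mathsf w(m)\neq0$ and $k_0$ is large, then $A\le|m|\le A/r$.

Cover $\Sigma$ by finitely many discs of radius $r/10$. One of them, $U$, has $M(U)\ge c|M|$. If $\mathsf w(m)\ne0$, another one $U'$, at distance at least $r/2$ from $U$, has $M(U')\ge c|m|$. As $\kappa\ge2$,
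\[
|m|^{\kappa-1}|M|\le(|m||M|)^{\kappa/2}\le C\big(M(U)M(U')\big)^{\kappa/2}.
\]
Near $U$ and $U'$ the field consists of two independent Dirichlet fields plus a smooth Gaussian function. So $M(U)M(U')$ has moments of every order less than $4/\gamma^2$. Since $\kappa/2<4/\gamma^2$, we may take for $\cN$ the maximum of the right side over such pairs.
\end{proof}

The exponent of integrability of $\cN$ depends only on $\gamma$. So for small $\delta$ the bounds on $\Phi_s(m)$ and $\Phi_s'(m)$ are in $L^{1+}$ throughout $\bS$. By interpolation, for $m,m'$ as in the lemma and $t\in[0,1]$,
\begin{align}
|\Phi_s(m')-\Phi_s(m)|&\le C(1+|s|)^2A^{\kappa-\sigma-t}|m'-m|^t\qquad(\sigma\ge0),\label{hol0}\\
\|\Phi'_s(m')-\Phi'_s(m)\|&\le C(1+|s|)^2A^{\kappa-1-\sigma-t}|m'-m|^t.\label{hol1}
\end{align}

The size of a loop rooted at $z$ is $r(\omega)=2\max|\omega|$, measured in the coordinate $w$. It is infinite if the loop leaves $B_{k_0}$. For each $k\ge k_1$,
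\begin{equation}\label{neg}
\sup_z\E\Big[|\Phi(M)|\int_{r\ge\rho_k}\bar\ell^{\,-\delta}d\Lambda_z\Big]<\infty .
\end{equation}
Indeed, by H\"older's inequality and \eqref{clock}, a bridge of duration $\tau$ contributes at most $C\tau^{-\delta}$ if $\tau\ge1$, and at most $C\tau^{-C}e^{-c/\tau}$ if $\tau\le1$.

Let $\cS=\{r<\rho_{k_1}\}$ be the set of small loops. The next three sections prove the following.

\begin{prop}\label{P:J}
The integral $J(s)=\E[\Phi(M)\int_\cS\bar\ell^{\,s}d\Lambda]$ converges absolutely for $1<\sigma\le1+\delta$. It continues to $\bS$, with $|J(s)|\lesssim1$ and at most simple poles at $0$ and $1$. The residue at $1$ is $a\,\E\Phi$, and near $0$,
\[
J(s)=\frac bs\,\E\Phi+2\,\pd_\cc\E\big[F(\mu)|M|^\kappa\big]+\mathsf k_0\,\E\Phi+O(s),
\]
where $\mathsf k_0$ depends only on $\gamma,\chi,k_0$.
\end{prop}

\section{Proof of Theorem \ref{T:main}: Small loops}

In this section we freeze the field outside $B_k$ and average over everything inside.

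\subsection{Scaling}

Let $\phi_n(u)=\re(\xi_nu^n)/\sqrt n$, where the $\xi_n$ are independent with independent standard normal real and imaginary parts. Let $\sh$ be the sum of $\sum_{n\ge1}\phi_n$ and an independent Dirichlet free field on $\D$. It has covariance $-\log|u-u'|$, so it is the restriction of a whole-plane free field. For $f$ harmonic on $\D$ with $f(0)=0$, and $0<R<1$, put
\[
f_R(u)=f(Ru)-\sum_{n\ge1}\big(1-\sqrt{1-R^{2n}}\big)\phi_n(u),\qquad \cG=\sum_{n\ge1}2^{-n}|\xi_n| .
\]
The variable $\cG$ has Gaussian tails. By the Schwarz lemma,
\begin{equation}\label{fR}
\sup_\D|f_R|\le CR(\|f\|+\cG)\qquad(R\le1/2).
\end{equation}

\begin{lemma}\label{L:zoom}
Let $j\ge k_0$. Given $\cF_j$, the field $h(\rho_jR\,\cdot)$ on $\D$ has the law of
\[
\fh_j(0)+N+\sh+f_R,\qquad f=\hat\fh_j,
\]
where $N$ is a centred normal variable of variance $\log(1/R)$, independent of $\sh$.
\end{lemma}

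\begin{proof}
Use the Markov property and the following identity for the Green function of the disc:
\[
G_\D(Ru,Ru')=G_\D(u,u')+\log\frac1R+\sum_{n\ge1}\frac{1-R^{2n}}n\re(u\bar u')^n.\qedhere
\]
\end{proof}

Note that $\E[(R^{\gamma Q}e^{\gamma N})^s]=R^{\psi(s)}$. If $R=\rho_k/\rho_j$, then in this representation $e^{S_k}=e^{S_j}R^{\gamma Q}e^{\gamma N}$ and $\hat h_k=\sh+f_R$.

Let $\Lambda^0$ be the planar loop measure rooted at $0$, and $T$ the Euclidean duration. Write a loop of size $R$ as $R\eta$. Brownian scaling gives $\Lambda^0=R^{-3}dR\otimes\sn(d\eta)$. Here $\sn$ is the law of $\mathsf b/r(\mathsf b)$, weighted by $r(\mathsf b)^2/\pi$, where $\mathsf b$ is a planar bridge of duration one.

For a loop $\eta$, let $\langle\cdot\rangle_0$ be the average over $u\in\eta$ with respect to Euclidean time. Let $\langle\cdot\rangle$ be the average with respect to the quantum clock of $\sh$, whose total mass we again call $\ell$. Put
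\[
\mathsf v_0=\langle|u|^2\rangle_0-|\langle u\rangle_0|^2,\qquad \mathsf v=\langle|u|^2\rangle-|\langle u\rangle|^2 .
\]
Since $E\int_0^1|\mathsf b_t|^2dt=1/3$ and $E|\int_0^1\mathsf b_tdt|^2=1/6$,
\begin{equation}\label{bridge}
\int T\,d\sn=\frac1\pi,\qquad\int\langle|u|^2\rangle_0\,d\sn=\frac1{3\pi},\qquad\int\mathsf v_0\,d\sn=\frac1{6\pi}.
\end{equation}
We write $\cE$ for integration over both $\eta\sim\sn$ and $\sh$. Then $\cE[\ell]=1/\pi$, and $\cE[\ell^t]<\infty$ for $t<4/\gamma^2$. The latter follows from the planar form of \eqref{clock} and H\"older's inequality, because a bridge of duration $T$ has size in $[1/2,1]$ with probability at most $Ce^{-c(T+1/T)}$.

By conformal invariance \cite{LW}, $\tau\Lambda_z=T\Lambda^0$ on loops in $B_{k_0}$, and $\tau/T$ is the time average of $e^{2\varphi}$. So Lemma \ref{L:zoom} gives, for $1<\sigma\le1+\delta$,
\begin{equation}\label{Zk}
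Z_k(s):=\E_z\Big[\int_{r<\rho_k}\ell^sd\Lambda_z\,\Big|\,\cF_k\Big]=\rho_k^{-2}e^{sS_k}\,I(s,\hat\fh_k,K\rho_k^2),
\end{equation}
where, for $|y|\le1$,
\[
I(s,f,y)=\int_0^1R^{\psi(s)-3}\;\cE\left[\ell^s\,\frac{\langle e^{\gamma f_R}\rangle^s}{\langle(1+yR^2|u|^2/4)^{-2}\rangle_0}\right]dR .
\]

\begin{lemma}\label{L:I}
The function $I$ continues to $\bS$, with at most simple poles at $0$ and $1$. We have $|I(s,f,y)|\lesssim e^{C\|f\|}$ and
\[
|I(s,f,y)-I(s,\tilde f,\tilde y)|\lesssim e^{C\|f\|+C\|\tilde f\|}\big(\|f-\tilde f\|+|y-\tilde y|\big).
\]
The residue at $1$ is $a$. Near $0$,
\begin{equation}\label{I0}
I(s,f,y)=\frac{y}{6\pi\gamma Q\,s}+q\,|\nabla f(0)|^2+c_0(y)+O(s),\qquad q=\frac\gamma{4Q}\cE[\mathsf v],
\end{equation}
where $c_0$ is a bounded function depending only on $\gamma$.
\end{lemma}

\begin{proof}
Let $P=\nabla f(0)$. On $|u|\le1/2$,
\[
f_R(u)=R\,P\cdot u+R^2\big(f^{(2)}(u)-\tfrac12\phi_1(u)\big)+O\big(R^3(\|f\|+\cG)\big),
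\]
where $f^{(2)}$ is a harmonic homogeneous quadratic. Expand the fraction in the definition of $I$ to second order in $R$. The remainder is at most $C(1+|s|)^3R^3e^{C(\|f\|+\cG)}$, which is integrable against $\ell^\sigma$.

The law of $(\eta,\sh)$ is rotation invariant. So the terms linear in $P\cdot u$ or $f^{(2)}$ integrate to zero, and the expectation equals
\[
\cE[\ell^s]+R^2\big(s\alpha_1(s)|P|^2+s\alpha_2(s)+y\alpha_3(s)\big)+O\big((1+|s|)^3e^{C\|f\|}R^3\big).
\]
Here
\[
\alpha_1=\tfrac{\gamma^2}4\cE\big[\ell^s(\mathsf v+s|\langle u\rangle|^2)\big],\qquad
\alpha_2=-\tfrac\gamma2\cE[\ell^s\langle\phi_1\rangle],\qquad
\alpha_3=\tfrac12\cE[\ell^s\langle|u|^2\rangle_0].
\]
Therefore
\[
I=\frac{\cE[\ell^s]}{\psi(s)-2}+\frac{s\alpha_1|P|^2+s\alpha_2+y\alpha_3}{\psi(s)}+I_{\rm rem},
\]
and $I_{\rm rem}$ is holomorphic on $\bS$ because $\psi(\sigma)>-1$ there. This gives the continuation and the first bound. The derivative of the fraction along a segment in $(f,y)$ has an expansion of the same kind, which gives the second bound.

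The residue at $1$ is $\cE[\ell]/\psi'(1)=a$. At $s=0$ the remainder $I_{\rm rem}$ does not depend on $f$. Since $\psi'(0)=\gamma Q$ and $\alpha_3(0)=1/(6\pi)$, we obtain \eqref{I0}.
\end{proof}

From now on $Z_k(s)$ denotes the right side of \eqref{Zk}, for all $s\in\bS$.

\subsection{Conformal invariance}

The constant $q$ measures how spread out the quantum clock is along a Brownian loop. It can be found exactly by comparing a loop with its inversion.

\begin{lemma}\label{L:q}
We have $\gamma Q\,\cE[\mathsf v]=2\int\mathsf v_0\,d\sn$. Hence $q=1/(12\pi Q^2)$.
\end{lemma}

\begin{proof}
Let $\iota(w)=1/w$ and $f=\log|\iota'|=-2\log|w|$. For a loop $\omega$ in $\C\setminus\{0\}$, define $\langle\cdot\rangle$ using a whole-plane free field, whose additive constant plays no role. Put
\[
D(\omega)=\frac1{\gamma Q}\,\E\log\langle e^{\gamma Qf}\rangle-\frac12\log\langle e^{2f}\rangle_0 .
\]
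Under $\iota$, Euclidean time is multiplied by $e^{2f}$. The quantum clock is multiplied by $e^{\gamma Qf}$ once the field is composed with $\iota$, and this preserves the law of the field modulo constants. As $f\circ\iota=-f$, each of the two averages is replaced by its reciprocal. Hence $D(\iota\omega)=-D(\omega)$.

Let $\vartheta\ge0$ be a nonzero smooth radial function with compact support in $\C\setminus\{0\}$ and $\vartheta\circ\iota=\vartheta$. Let $\vartheta(\omega)$ be its average along $\omega$ with respect to spherical time, and let $\mathsf d(\omega)$ be the spherical diameter. Both are invariant under $\iota$, and so is the measure $d^2z\otimes\Lambda^0$ on unrooted loops \cite{LW}. Thus, for a small fixed $\eps_0$,
\begin{equation}\label{zero}
\int\mathbf 1_{\{\eps<\mathsf d(\omega)<\eps_0\}}\,\vartheta(\omega)D(\omega)\,d^2z\,\frac{dR}{R^3}\,\sn(d\eta)=0,\qquad\omega=z+R\eta .
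\end{equation}

Since $\diam\eta\in[1/2,1]$, the error terms below are uniform in $\eta$. We have $D=O(R)$ and $\mathsf d=2R\diam\eta/(1+|z|^2)+O(R^2)$. Replace $\mathsf d$ by its leading term. At the lower cut-off this changes the range of $R$ by $O(\eps^2)$, so the integral changes by $O(1)$. The new cut-off is invariant under rotations of $\eta$.

Now $\vartheta(\omega)=\vartheta(z)+R\nabla\vartheta(z)\cdot\langle u\rangle_0+O(R^2)$. For either average,
\[
t^{-1}\log\langle e^{tf}\rangle=\langle f\rangle+\tfrac t2\big(\langle f^2\rangle-\langle f\rangle^2\big)+O(R^3).
\]
The whole-plane field modulo constants is invariant under similarities, so the averages can be computed on $\eta$. Expand $f$ around $z$ and average over rotations of $\eta$. The term of order $R$ vanishes. So does the term containing the Hessian of $f$, since $f$ is harmonic. What remains of $\vartheta(\omega)D(\omega)$ is
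\[
R^2\Big(c(\eta)\,\nabla\vartheta\cdot\nabla f+\tfrac14\vartheta|\nabla f|^2\big(\gamma Q\,\E[\mathsf v]-2\mathsf v_0\big)\Big)+O(R^3),
\]
with $c(\eta)$ bounded. Also $\int\nabla\vartheta\cdot\nabla f\,d^2z=0$. So \eqref{zero} becomes
\[
\log(\eps_0/\eps)\,\Big(\gamma Q\,\cE[\mathsf v]-2\int\mathsf v_0\,d\sn\Big)\int\vartheta|\nabla f|^2d^2z=O(1).
\]
Let $\eps\to0$, and use \eqref{bridge} for the value of $q$.
\end{proof}

\section{Proof of Theorem \ref{T:main}: Analytic continuation}

If the observable did not depend on the mass near $z$, Lemma \ref{L:I} would already give the continuation. We restore this mass one scale at a time. Near $s=0$ the resulting series diverges, but it is geometric up to a summable error, and so it can be resummed.

Fix $z$. For $k\ge k_1$ define
\begin{align*}
J_k(s)&=\E\Big[\Phi_s(M)\int_{\rho_k\le r<\rho_{k_1}}\ell^sd\Lambda_z+\Phi_s(M_k)Z_k(s)\Big],\\
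V_k(s)&=\rho_k^{-2}\,\E\big[\Phi_s'(M_k;z)\,e^{(1+s)S_k}\big].
\end{align*}
For $\sigma>1$, both $|\Phi_s(M)|$ and $|\Phi_s(M_k)|$ are at most $CA^{\kappa-\sigma}$. By \eqref{Zk} and Lemma \ref{L:zoom},
\[
\E\Big[A^{\kappa-\sigma}\int_{r<\rho_k}\ell^\sigma d\Lambda_z\Big]\le C_\sigma\rho_k^{\psi(\sigma)-2}.
\]
So $J(s)$ converges absolutely, and $J(s)=\lim_k\int J_k(s)\,v(dz)$ for $\sigma>1$. Using also \eqref{neg}, the bound $\bar\ell^{\,\sigma}\le\bar\ell^{\,-\delta}+\bar\ell^{\,1+\delta}$ and Lemma \ref{L:I}, we see that each $J_k$ is meromorphic on $\bS$. It has polynomial growth and at most simple poles at $0$ and $1$. Each $V_k$ is holomorphic with polynomial growth.

Let $Y_k=\int_{\rho_{k+1}\le r<\rho_k}\ell^sd\Lambda_z$. The identity $Z_k=\E_z[Y_k+Z_{k+1}\mid\cF_k]$ holds for $\sigma>1$, and hence on $\bS$. Therefore
\begin{equation}\label{incr}
J_{k+1}-J_k=\E\Big[\big(\Phi_s(M)-\Phi_s(M_k)\big)Y_k+\big(\Phi_s(M_{k+1})-\Phi_s(M_k)\big)Z_{k+1}\Big].
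\end{equation}

\subsection{One scale}

By scaling, there are functionals $Y,Z,U$, depending on $s$ and $\gamma$ but not on $k$, $z$ or $\Sigma$, such that with $y=K\rho_k^2$,
\[
Y_k=\rho_k^{-2}e^{sS_k}Y(\hat h_k,y),\qquad Z_{k+1}=\rho_k^{-2}e^{sS_k}Z(\hat h_k,y),
\]
\[
M(B_k)Y_k+M(B_k\setminus B_{k+1})Z_{k+1}=\rho_k^{-2}e^{(1+s)S_k}U(\hat h_k,y).
\]
Adding a bounded function $f$ to a field changes masses and clocks by a factor of at most $e^{\gamma\sup|f|}$. Together with Lemma \ref{L:I} this gives, for $|\sigma|\le\delta$ and $f$ harmonic with $f(0)=0$,
\begin{equation}\label{Ulip}
|U(\sh+f,y)-U(\sh,0)|\lesssim\big(\sup_\D|f|+|y|\big)\,e^{C\sup_\D|f|}\,\Upsilon(\sh),\qquad |U(\sh,0)|\lesssim\Upsilon(\sh),
\end{equation}
for some $\Upsilon(\sh)\in L^{1+}$. Put
\[
\beta(s)=\E[U(\sh,0)],\qquad\varkappa(s)=2^{2-\psi(1+s)} .
\]
The function $\beta$ depends only on $\gamma$. It is holomorphic for $|\sigma|\le\delta$, because \eqref{I0} has no pole when $y=0$.

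Let $m_k=M(B_k)+e^{S_k}$ and $H_k=\rho_k^2(|Y_k|+|Z_{k+1}|)+e^{\sigma S_k}$. Suppose that $k_0\le j<k$, $t\ge0$, $1\le n\le2$ and $n(t+|\sigma|)\le1+3\theta$, where $n$ need not be an integer. Then
\begin{equation}\label{mom}
\E_z\big[(m_k^tH_k)^n\mid\cF_j\big]\lesssim e^{C\|\hat\fh_j\|}\,e^{n(t+\sigma)S_j}\,(\rho_k/\rho_j)^{\psi(n(t+\sigma))}.
\end{equation}
To see this, apply Lemma \ref{L:zoom} and factor out $e^{n(t+\sigma)S_k}$, which is conditionally independent of $\hat h_k$. The rest is bounded by H\"older's inequality. Indeed masses and clocks of $\sh$ have moments of order $\pm(1+4\theta)$, and the other factors have all moments by \eqref{fR} and Lemma \ref{L:I}. The same argument bounds the conditional moments of $m_k$ and of $e^{C\|\hat\fh_k\|}e^{S_k}$ alone, of order up to $1+3\theta$.

\begin{lemma}\label{L:incr}
There is $c>0$ such that for all large $k$:
\begin{itemize}
\item[(i)] if $\sigma\ge\delta/2$, then $|J_{k+1}-J_k|\lesssim\rho_k^c$;
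\item[(ii)] if $|\sigma|\le\delta$, then $|J_{k+1}-J_k-\beta V_k|\lesssim\rho_k^c$ and $|V_{k+1}-\varkappa V_k|\lesssim\rho_k^c$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Use \eqref{hol0} in \eqref{incr} with $t=\min(1,p-\sigma)$, so that $\sigma+t\in[1+\delta/2,p]$. By \eqref{mom} with $j=k_0$ and Lemma \ref{L:env},
\[
|J_{k+1}-J_k|\lesssim\rho_k^{-2}\,\E[A^{\kappa-\sigma-t}m_k^tH_k]\lesssim\rho_k^{\psi(\sigma+t)-2}.
\]

(ii) Let $j=\lceil(1-\nu)k\rceil$ and $R=\rho_k/\rho_j$. We need two estimates. First, apply H\"older's inequality given $\cF_{k_0}$, with exponents $p/(\theta-\sigma)$ and $p/(1+\sigma)$. By \eqref{mom} and the choice of $\nu$,
\begin{equation}\label{e1}
\rho_k^{-2}\,\E\big[A^{\kappa-p}M(B_j)^{\theta-\sigma}m_kH_k\big]\lesssim\rho_k^{-2}\rho_j^{\psi(p)}\le\rho_k^c .
\end{equation}
Second, with $C_\gamma$ depending only on $\gamma$,
\begin{equation}\label{e2}
\E\big[\|\Phi_s'(M_j)\|\,e^{C\|\hat\fh_j\|}e^{(1+\sigma)S_j}\big]\lesssim\rho_j^{2-C_\gamma\delta}.
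\end{equation}
To prove \eqref{e2}, note that by \eqref{hol1},
\[
\|\Phi'_s(M_j)\|\lesssim\|\Phi'_s(M_{k_1})\|+A^{\kappa-1-\sigma-2\delta}M(B_{k_1})^{2\delta}.
\]
The first term is $\cF_{k_1}$-measurable and in $L^{1+}$, so it contributes $\lesssim\rho_j^{\psi(1+\sigma)}$. For the second, apply H\"older's inequality given $\cF_{k_0}$, with exponents $1/(2\delta)$ and $1/(1-2\delta)$. It contributes $\lesssim\rho_j^{(1-2\delta)\psi((1+\sigma)/(1-2\delta))}$. Both exponents are $2+O(\delta)$.

Now write the two differences in \eqref{incr} as integrals of $\Phi'_s(m;x)$ along segments. Here $M_k\le m\le M$ and $x\in B_k$. By \eqref{hol1},
\[
|\Phi'_s(m;x)-\Phi_s'(M_j;z)|\lesssim A^{\kappa-p}M(B_j)^{\theta-\sigma}+\rho_k\|\Phi_s'(M_j)\| .
\]
The first error is controlled by \eqref{e1}. By \eqref{mom} and \eqref{e2}, the second contributes $\lesssim\rho_k^{1-C_\gamma\delta}$. Up to these errors, $J_{k+1}-J_k$ equals
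\[
\rho_k^{-2}\,\E\big[\Phi_s'(M_j;z)\,e^{(1+s)S_k}\,U(\hat h_k,K\rho_k^2)\big].
\]
Given $\cF_j$, write $\hat h_k=\sh+f_R$ as in Lemma \ref{L:zoom}. By \eqref{fR}, \eqref{Ulip} and \eqref{e2}, replacing the last factor by $U(\sh,0)$ costs
\[
\lesssim\rho_k^{-2}\rho_j^{2-C_\gamma\delta}R^{\psi(1+\sigma)+1}\lesssim\rho_k^{\nu-C_\gamma\delta}.
\]
The exponent is positive for small $\delta$. Since $\sh$ is independent of $\cF_j$ and $S_k$, the factor $U(\sh,0)$ integrates to $\beta(s)$. Finally \eqref{e1} lets us replace $M_j$ by $M_k$, which leaves $\beta V_k$.

In the same way we may replace $M_{k+1}$ by $M_k$ in $V_{k+1}$. Integrating over $S_{k+1}-S_k$ then gives $\varkappa V_k$.
\end{proof}

\subsection{Resummation}

We have $|\varkappa(s)|=2^{2-\psi(1+\sigma)-\gamma^2(\im s)^2/2}$. So for small $\delta$, the only zero of $1-\varkappa$ with $|\sigma|\le\delta$ is a simple zero at $0$, and $1-\varkappa$ is bounded below away from it. Put
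\begin{equation}\label{Jt}
\tilde J_k=J_k+\frac{\beta}{1-\varkappa}\,V_k .
\end{equation}
By Lemma \ref{L:incr}(ii), $|\tilde J_{k+1}-\tilde J_k|\lesssim\rho_k^c$ for $|\sigma|\le\delta$. Thus $\tilde J_k$ converges for $|\sigma|\le\delta$, and $J_k$ converges for $\sigma\ge\delta/2$. On the overlap $|\varkappa|<1$, so $V_k\to0$ and the two limits agree.

Integrating over $z$, we obtain the continuation of $J$ and the bound $|J|\lesssim1$. The convergence is uniform on circles around $0$ and $1$. By Cauchy's formula it extends inside these circles, the poles remain at most simple, and the Laurent coefficients converge. Also, by the maximum principle,
\begin{equation}\label{rate}
|V_{k+1}(0)-V_k(0)|\le C\rho_k^c .
\end{equation}

\section{Proof of Theorem \ref{T:main}: Identification}

It remains to compute the Laurent coefficients. Let $G_{\rm reg}=G+\log d$, which is smooth near the diagonal, and let $W(x)=G_{\rm reg}(x,x)$. Define
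\begin{align*}
\cD&=\E\Big[\int\Phi'(M;x)W(x)M(dx)+\iint\Phi''(M;x,y)G(x,y)M(dx)M(dy)\Big],\\
\cH&=\E\big[\Phi(M)\log|M|\big].
\end{align*}
We write $x_k\equiv y_k$ if $x_k-y_k=c_k\E\Phi+o(1)$, where $c_k$ depends only on $\gamma,\chi,k_0,k$. We will often use Euler's identity $\int\Phi_s'(M;x)M(dx)=(\kappa-s)\Phi_s(M)$.

\begin{lemma}\label{L:dc}
We have $\displaystyle 2\,\pd_\cc\E[F(\mu)|M|^\kappa]=\frac{\gamma^2}{6Q(Q-\gamma)}\,\cD-b\,\cH$.
\end{lemma}

\begin{proof}
Regard $\gamma$ and $\kappa$ as independent variables. The derivative in $\kappa$ is $\cH$. The derivative in $\gamma$ is $\gamma\cD$, by Kahane's interpolation formula \cite{Kah}.

In detail, let $X^r$ be a smooth mollification of $X$ at range $r$, with covariance $G^r$, and let $M^r=\exp(\gamma X^r-\frac{\gamma^2}2G^r(x,x)+\frac{\gamma^2}2W)\,v$. Gaussian integration by parts gives the formula with $M^r,G^r$ in place of $M,G$. We have $|G^r|\le C+|G|$. The moment bounds on $\cN$ and $\cU_2$ hold for $M^r$ by the same proofs, uniformly in $r$ and locally uniformly in $(\gamma,\kappa)$. So we may let $r\to0$ in the integrated formula. The same bounds show that both derivatives are continuous.

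Finally, \eqref{ddk} gives $d\gamma/d\cc=\gamma/(12Q(Q-\gamma))$. Since $d\kappa/d\gamma=-4\chi/\gamma^3$ and $\gamma^2Q(Q-\gamma)=4-\gamma^4/4$, we get $2\,d\kappa/d\cc=-b$.
\end{proof}

Let $\bar X_k$ be the average of $X$ on $\pd B_k$, and let $P_k=\nabla\fh_k(0)$. Under $\E$ both are centred Gaussian. We have $S_k=\gamma\bar X_k+\gamma Q\log\rho_k+O(\rho_k^2)$, with a deterministic error. For $y\notin B_k$, the function $G(\cdot,y)$ on $B_k$ is harmonic plus a fixed radial function. Hence for such $y$,
\begin{equation}\label{covs}
\cov(\bar X_k,X(y))=G(z,y)+O(\rho_k^2),\qquad\cov(P_k,X(y))=\nabla_zG(z,y),
\end{equation}
and the error does not depend on $y$. Also $\var\bar X_k=\log(1/\rho_k)+W(z)+O(\rho_k)$. The functions in \eqref{covs} are bounded off $B_k$, which justifies the integrations by parts below.

\subsection{Contribution of the thick points}

\begin{lemma}\label{L:V}
The residue of $J$ at $1$ is $a\,\E\Phi$. Moreover
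\[
\int V_k(0)\,dv\to\kappa\,\E\Phi,\qquad\int V_k'(0)\,dv\equiv\gamma^2\cD-\kappa\cH .
\]
\end{lemma}

\begin{proof}
By Girsanov's theorem, weighting by $M(dz)$ shifts $X$ by $\gamma G(z,\cdot)$. By \eqref{covs}, weighting by $\rho_k^{-2}e^{S_k}v(dz)$ has the same effect outside $B_k$, up to a constant $O(\rho_k^2)$. So for $\Psi$ homogeneous in its first argument,
\begin{equation}\label{root}
\int\rho_k^{-2}\E[e^{S_k}\Psi(M_k,z)]\,v(dz)=\E\int(1+O(\rho_k))\,\Psi(M_k,z)\,M(dz).
\end{equation}
As $M$ has no atoms, $M_k\to M$ for every $z$. For $\Psi=\Phi_1(m)$ or $\Phi'(m;z)$ the integrand is at most $C\cN/|M|$, so dominated convergence applies. The same holds for $\pd_s\Phi_s'(m;z)|_{s=0}$, which contains a harmless factor $\log|m|$. It also holds for $\Psi=\int\Phi''(m;z,y)G(z,y)m(dy)$, because
\[
\int|G(z,y)|\,m(dy)\le|m|\,(\cU_n|M|/\underline A)^{1/n}
\]
and we may take $n$ large.

The residue of $J_k$ at $1$ is $a\rho_k^{-2}\E[e^{S_k}\Phi_1(M_k)]$, and $\Phi_1(M)|M|=\Phi(M)$. This proves the first claim. The second follows from Euler's identity, and by \eqref{rate} it holds with error $O(\rho_k^c)$.

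In $V_k'(0)$ the derivative falls on $\Phi'_s$ or on the exponential. After integration over $z$, the first term tends to $\E[\pd_s((\kappa-s)\Phi_s(M))]_{s=0}=-\E\Phi-\kappa\cH$. The second is $\rho_k^{-2}\E[S_ke^{S_k}\Phi'(M_k;z)]$. Integrating by parts in $\bar X_k$, it equals
\begin{multline*}
\big(\psi'(1)\log\rho_k+\gamma^2W(z)+O(\rho_k)\big)V_k(0)\\
+\gamma^2\rho_k^{-2}\E\Big[e^{S_k}\int\Phi''(M_k;z,y)\big(G(z,y)+O(\rho_k^2)\big)M_k(dy)\Big].
\end{multline*}
By \eqref{root}, its integral over $z$ is $\kappa\psi'(1)\log\rho_k\,\E\Phi+\gamma^2\cD+o(1)$.
\end{proof}

\begin{lemma}\label{L:beta}
The residue of $\beta/(1-\varkappa)$ at $0$ is $\displaystyle\beta_*=\frac{\gamma}{6Q^2(Q-\gamma)}$.
\end{lemma}

\begin{proof}
Take $s=0$, $y=0$ and the field $\sh$, whose area measure has mean $d^2u$. Then $Y$ is deterministic. By \eqref{I0}, $Z=q|P|^2+4c_0(0)$, where $P$ is the gradient at $0$ of the harmonic extension of $\sh$ from the circle of radius $1/2$.

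Let $\bar I=\E[I(0,\sum_n\phi_n,0)]$. Scale invariance gives $\E Z=4\bar I$. The identity preceding \eqref{incr}, applied to $\sh$, gives $\bar I=Y+\E Z$. Hence $Y=-\frac34\E Z$.

Weighting by the area measure at a point $u$ with $|u|>1/2$ shifts $P$ by a vector of length $\gamma/|u|$. Therefore
\[
\beta(0)=\pi Y+\tfrac{3\pi}4\E Z+q\gamma^2\int_{1/2<|u|<1}\frac{d^2u}{|u|^2}=2\pi q\gamma^2\log2 .
\]
Divide by $-\varkappa'(0)=\gamma(Q-\gamma)\log2$ and use Lemma \ref{L:q}.
\end{proof}

\subsection{Contribution of the typical points}

Put $b_0=K/(6\pi\gamma Q)=\chi/(3\gamma Q)$.

\begin{lemma}\label{L:Jk}
The residue of $\int J_k\,dv$ at $0$ tends to $b_0\E\Phi$. Its constant term at $0$ is $\equiv2\pi q\gamma^2\cD-b_0\cH$.
\end{lemma}

\begin{proof}
By \eqref{Zk} and \eqref{I0}, the residue of $J_k$ is $b_0\E[\Phi(M_k)]$. This proves the first claim. The constant term of $J_k$ is
\begin{multline}\label{ct}
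\Lambda_z(\rho_k\le r<\rho_{k_1})\,\E\Phi+\rho_k^{-2}c_0(K\rho_k^2)\,\E[\Phi(M_k)]\\
+b_0\,\E\big[\Phi(M_k)(S_k-\log|M_k|)\big]+q\,\E\big[\Phi(M_k)|P_k|^2\big].
\end{multline}
We integrate each term over $z$. The first is $\equiv0$, since the metric on $B_{k_0}$ depends only on $K$.

By \eqref{hol1}, $\Phi(M)-\Phi(M_k)=\int_{B_k}\Phi'(M;x)M(dx)+O(A^{\kappa-p}M(B_k)^p)$. The error has expectation $O(\rho_k^{\psi(p)})$. By Fubini's theorem and Euler's identity,
\begin{equation}\label{hole}
\int\E[\Phi(M_k)]\,dv=(1-\pi\kappa\rho_k^2)\,\E\Phi+o(\rho_k^2).
\end{equation}
So the second term of \eqref{ct} is $\equiv0$.

For the third, integration by parts gives
\[
\E[\Phi(M_k)S_k]=\E[S_k]\,\E[\Phi(M_k)]+\gamma^2\,\E\int\Phi'(M_k;x)\big(G(z,x)+O(\rho_k^2)\big)M_k(dx).
\]
The last integral is dominated by $C\cN\cU_1$, and $\int G(z,x)v(dz)=0$. So the third term is $\equiv-b_0\cH$.

For the fourth, two integrations by parts give
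\[
\E[\Phi(M_k)|P_k|^2]=\E|P_k|^2\,\E[\Phi(M_k)]+\gamma^2\,\E[T_1+T_2],
\]
where
\begin{align*}
T_1&=\int\Phi'(M_k;x)\,|\nabla_zG(z,x)|^2M_k(dx),\\
T_2&=\iint\Phi''(M_k;x,y)\,\nabla_zG(z,x)\cdot\nabla_zG(z,y)\,M_k(dx)M_k(dy).
\end{align*}
Up to a constant depending only on $K$, we have $\E|P_k|^2=2\rho_k^{-2}+\nabla_x\cdot\nabla_yG_{\rm reg}(z,z)$. On the diagonal $\nabla_x\cdot\nabla_yG_{\rm reg}=\frac12\Delta_gW-\Delta_xG_{\rm reg}$, and $\Delta_xG_{\rm reg}$ depends only on $K$. Since $\int\Delta_gW\,dv=0$, \eqref{hole} shows that $\int\E|P_k|^2\,\E[\Phi(M_k)]\,dv\equiv0$.

In $T_1$ we may replace $\Phi'(M_k;x)$ by $\Phi'(M;x)$. For $x\notin B_{k_1}$ this follows by dominated convergence. For $x\in B_{k_1}$, \eqref{hol1} and H\"older's inequality bound the expected error by
\[
C\sum_{i=k_1}^{k}\rho_i^{-2}\,\E\big[A^{\kappa-p}M(B_k)^\theta M(B_i)\big]\le C\sum_{i=k_1}^k\rho_i^{\psi(p)-2}(\rho_k/\rho_i)^{\theta\psi(p)/p}\longrightarrow0 .
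\]
By Green's formula, the integral of $|\nabla_zG(z,x)|^2$ over those $z$ for which $x\notin B_k$ is $2\pi(\log(1/\rho_k)+W(x))+o(1)$, uniformly in $x$. With Euler's identity this gives
\[
\int\E[T_1]\,dv\equiv2\pi\,\E\int\Phi'(M;x)W(x)M(dx).
\]

For $T_2$, use $M_k(B_i)\le|M_k|^{1-p/2}M(B_i)^{p/2}$. With absolute values inside the integral, and for every $k\le\infty$, it is at most
\[
C\cN+CA^{\kappa-p}\Big(\sum_{i\ge k_1}\rho_i^{-1}M(B_i)^{p/2}\Big)^2 .
\]
By Minkowski's inequality the expectation of this is bounded in $z$, since $\sum_i\rho_i^{\psi(p)/2-1}<\infty$. So we may let $k\to\infty$ and integrate first over $z$. As $\int\nabla_zG(z,x)\cdot\nabla_zG(z,y)\,v(dz)=2\pi G(x,y)$, we conclude that $\int\E[T_1+T_2]\,dv\equiv2\pi\cD$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:J}]
Only the expansion at $0$ remains. Insert Lemmas \ref{L:V}, \ref{L:beta} and \ref{L:Jk} in \eqref{Jt}. The residue of $J$ is $(b_0+\kappa\beta_*)\E\Phi$, and
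\[
b_0+\kappa\beta_*=\frac{\chi}{3\gamma Q}+\frac{\chi}{6Q(Q-\gamma)}=\frac{4\chi}{6\gamma^2Q(Q-\gamma)}=b .
\]
Since $2\pi q=1/(6Q^2)$, the constant term of $\int\tilde J_k\,dv$ is
\[
\equiv\gamma^2(2\pi q+\beta_*)\cD-(b_0+\kappa\beta_*)\cH=\frac{\gamma^2}{6Q(Q-\gamma)}\cD-b\cH .
\]
By Lemma \ref{L:dc} this is $2\pd_\cc\E[F(\mu)|M|^\kappa]$. The constant terms converge as $k\to\infty$. Taking one observable with $\E\Phi\ne0$, we see that the numbers $c_k$ hidden in $\equiv$ converge. Their limit is $\mathsf k_0$.
\end{proof}

\section{Proof of Theorem \ref{T:main}: Large loops}

Large loops carry the zero eigenvalue and the dependence on the conformal structure. Let $\varrho$ be the image of $\Lambda|_{\cS^c}$ under $\bar\ell$, minus $\mathbf 1_{\{t>1\}}dt/t$. By Lemma \ref{L:trace}, for $1<\sigma\le1+\delta$,
\begin{equation}\label{split}
\Gamma(s)\zeta(s)=\int_0^\infty t^s(\Theta(t)-1)\frac{dt}t=\int_\cS\bar\ell^{\,s}d\Lambda+\int t^s\varrho(dt)-\frac1s .
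\end{equation}

\begin{lemma}\label{L:IR}
We have $\E[|\Phi(M)|\int(t^{-\delta}+t^{1+\delta})|\varrho|(dt)]<\infty$. Almost surely on $\{\Phi(M)\neq0\}$, the total mass of $\varrho$ is $-\log\det'\Delta_g$ plus a constant depending only on $\chi$ and $k_0$.
\end{lemma}

\begin{proof}
The part $t\le1$ is covered by \eqref{neg}. On $t>1$, $\varrho$ is $(\Theta-1)dt/t$ minus the image of $\Lambda|_\cS$. So
\[
\int_1^\infty t^{1+\delta}|\varrho|(dt)\le\sum_{n\ge1}\lambda_n^{-2}+\int_\cS\bar\ell^{\,1+\delta}d\Lambda .
\]
The second term is covered by Proposition \ref{P:J}. On functions of $\mu$-mean zero, the inverse of minus the generator is the compression of the kernel $G/\pi$. So the first term is at most $\cU_2$.

Define $\varrho_0$ like $\varrho$, with the duration $\tau$ in place of $\bar\ell$. The analogue of \eqref{split} holds for the smooth surface, and $\int_\cS\tau^sd\Lambda$ depends only on $s,\chi,k_0$. Comparing constant terms at $s=0$ shows that $\varrho_0$ has the stated total mass.

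The sets $\cS^c$ and $\{\tau>1\}$ differ by a set of finite measure. Hence the masses of $\varrho$ and $\varrho_0$ differ by the limit as $\lambda\downarrow0$ of
\[
\int_{\tau>1}(e^{-\lambda\bar\ell}-e^{-\lambda\tau})\,d\Lambda=\sum_{n\ge0}\int_1^\infty\big(e^{-\tau e_n(\lambda)}-e^{-\tau(e_n(0)+\lambda)}\big)\frac{d\tau}\tau .
\]
Here $e_n(\lambda)$ are the eigenvalues of $-\frac12\Delta_g+\lambda\mu$ on $L^2(v)$. We have used the Feynman--Kac formula, which applies because $\cU_2<\infty$ puts $\mu$ in the Kato class. Since $e_n(\lambda)\downarrow e_n(0)$, the sum over $n\ge1$ tends to $0$. First order perturbation theory gives $e_0(\lambda)=\lambda+o(\lambda)$, as $\mu$ and $v$ both have mass one. So the term $n=0$ is $\log(\lambda/e_0(\lambda))+o(1)$, which also tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\Xi(s)=\LL_\cc[F\,\Gamma(s)\zeta(s)]$. By \eqref{split}, Proposition \ref{P:J} and Lemma \ref{L:IR}, $\Xi$ continues to $\bS$ with polynomial growth and at most simple poles at $0$ and $1$. The residue at $1$ is $a\LL_\cc[F]$. Near $0$,
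\begin{equation}\label{Xi}
\Xi(s)=\frac{b-1}s\,\LL_\cc[F]+2\,\pd_\cc\LL_\cc[F]+\mathsf k\,\LL_\cc[F]+O(s).
\end{equation}
Here the term $-\log\det'\Delta_g$ of Lemma \ref{L:IR} has supplied the derivative of the prefactor in \eqref{defL}.

So far $\mathsf k$ depends on $\gamma,\chi,k_0$. But $\Xi$ does not involve $k_0$, and any two pairs $(\Sigma,F)$ can be treated with the same large $k_0$. So $\mathsf k$ depends only on $\gamma$ and $\chi$. Dividing by $\Gamma(s)$ gives the statement about $\zeta$.

On the line $\sigma=1+\delta$ we have $|\Xi(s)|\le C|\Gamma(s)|$, which decays faster than any power of $|\im s|$. By the Phragm\'en--Lindel\"of convexity theorem, such decay then holds uniformly for $-\delta/2\le\sigma\le1+\delta$. Mellin inversion gives
\begin{equation}\label{mellin}
\LL_\cc[F(\Theta(t)-1)]=\frac1{2\pi i}\int\Xi(s)\,t^{-s}ds,\qquad
-\LL_\cc[F\log{\det}_\eps]=\frac1{2\pi i}\int\Xi(s)\,\eps^{-s}\frac{ds}s ,
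\end{equation}
both integrals being along $\sigma=1+\delta$. Move the contour to $\sigma=-\delta/2$. By \eqref{Xi}, the second integral equals
\[
C_\eps\,\LL_\cc[F]+2\,\pd_\cc\LL_\cc[F]+O(\eps^{\delta/2}).
\]
This is \eqref{main}, with $\delta_0=\delta/2$.
\end{proof}

For Corollary \ref{C:cov}, apply \eqref{main} to $F$ and to $1$, and use the quotient rule. On a torus $\kappa=0$, so $\LL_\cc[1]=(\det'\Delta_g)^{-\cc/2}$, which gives the second statement.

\section{Proof of Theorem \ref{T:heat}}

Moving the contour in the first integral of \eqref{mellin} gives
\[
\LL_\cc[F\,\Theta(t)]=(a/t+b)\,\LL_\cc[F]+O(t^{\delta_0}).
\]
In genus at least one we may take $F=1$.

On the sphere we have to fix the M\"obius gauge with an observable. By the uniform embedding theorem of Ang, Holden and Sun \cite{AHS}, $\LL_\cc$ is a constant multiple of the law of $f_*\mu$, where $\mu$ is the unit area quantum sphere and $f$ is independently distributed according to Haar measure on the M\"obius group. The function $\Theta$ is M\"obius invariant. So it is enough to find an observable $F_0$ with $\int F_0(f_*\mu)\,df=1$ for every probability measure $\mu$ without atoms.

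View the sphere as the boundary of hyperbolic space $\mathbb H^3$, and let $\mathsf V_\mu$ be the gradient of the $\mu$-average of the Busemann functions. At the origin,
\[
\mathsf V_\mu=-\int x\,\mu(dx),\qquad\nabla\mathsf V_\mu=\mathrm{Id}-\int xx^{\mathsf T}\mu(dx).
\]
This vector field has a single zero, the conformal barycentre \cite{DE}, which is nondegenerate and of index one. Also $|\mathsf V_\mu|\to1$ at infinity.

The tangent bundle of $\mathbb H^3$ has a Thom form which is invariant under the M\"obius group and supported on vectors of length at most $1/2$: take the form of \cite{MQ} and compress the fibres radially. Its pull-back by $\mathsf V_\mu$ has integral one. The density of this pull-back at the origin is a smooth function $F_0(\mu)$ of the two moments above. It vanishes when $|\int x\,d\mu|>1/2$, so $F_0$ is an observable. By invariance, the density at $f^{-1}(0)$ is $F_0(f_*\mu)$. Hence $\int F_0(f_*\mu)\,df=1$ for a suitable normalisation of Haar measure. \qed

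\end{document}
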